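# Smoothed residual methods for estimating Gaussian mixtures with optimal robustness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study density estimation from data whose law lies at an unknown total variation distance $\eta$ from a mixture of $k$ Gaussians in $\mathbb R^d$. We construct an estimator with error $C\eta+\varepsilon$, where $C$ is an absolute constant. For every fixed $k$ it is computed in time $(db)^{\operatorname{polylog}(1/\varepsilon)}$, where $b$ is the logarithm of the parameter range. No separation of components or lower bound on weights is assumed. Earlier efficient estimators in this generality had error $\eta^{c_k}$. We also prove that, for statistical query algorithms, the optimal error costs $d^{2^{\Omega(\sqrt k)}}$ already when $\varepsilon=2^{-O(\sqrt k)}$.

## 1 Introduction

### 1.1 Motivations

A Gaussian mixture is seldom an exact description of data. Some observations are spurious, and others are systematically lost. Both effects are captured by assuming only that the sampling distribution is within total variation distance $\eta$ of a mixture. The best possible error is then of order $\eta$. Minimum distance estimators attain it, but they take time exponential in the dimension.

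For one Gaussian with identity covariance, the cost of this error is understood. Diakonikolas, Kane and Stewart (2017) attained it in time $O_\eta(d^{O(\sqrt{\log(1/\eta)})})$ and showed that statistical query algorithms need complexity $d^{\Omega(\log^{1/4}(1/\eta))}$. Quasi-polynomial time is therefore the natural target. We reach that target for general mixtures with any fixed number of components (Theorem 4.1). We also show that the exponent cannot be polynomial in both $k$ and $\log(1/\varepsilon)$ in the statistical query model (Theorem 5.1).

The main difficulty comes from components whose weight is a small multiple of $\eta$. They cannot be ignored, yet they may be extremely thin and lie inside much heavier components.

### 1.2 Literature Review

Moitra and Valiant (2010) learned uncontaminated mixtures in polynomial time for fixed $k$. Efficient robust estimation of one Gaussian began with Diakonikolas et al. (2016) and Lai, Rao and Vempala (2016). Diakonikolas et al. (2018) obtained error $O(\eta)$ for one Gaussian when observations can be added but not deleted.

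For mixtures, Liu and Moitra (2021) and Bakshi et al. (2022) obtained error $O_k(\eta^{c_k})$ in polynomial time, the latter without assumptions on the mixture. The closest work to ours is Liu and Moitra (2022). They obtained error $\eta\operatorname{polylog}(1/\eta)$ in polynomial time when the weights are bounded below and the variances are bounded above and below. Ashtiani et al. (2020) obtained error $O(\eta)$ in exponential time. The recent polynomial-time estimators of He and Cheng (2026) and Tuan and Hiep (2026) concern location mixtures. Without contamination, Diakonikolas, Kane and Stewart (2017) proved a statistical query lower bound of $d^{\Omega(k)}$.

Several ingredients of our proofs come from earlier work. Sums of polynomial multiples of Gaussians were used as hypotheses by Liu and Moitra (2022), and $L_1$ polynomial regression by Kalai et al. (2008). Reweighting observations to control moments goes back to Diakonikolas et al. (2016). Restricting functions to Gaussian circles appears in Kane (2011) and Eskenazis and Ivanisvili (2020). Gatmiry, Kelner and Lee (2024) carried warm starts through decreasing noise levels for spherical mixtures. We use the list decoder of Ivkov and Kothari (2022) as a subroutine.

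Section 2 fixes the model. Section 3 constructs a list of candidate estimates, and Section 4 selects one. Section 5 gives the lower bound, and Section 6 discusses what remains open. The longer proofs are in the appendices.

## 2 Data and Model

Let $d\ge2$ and $b\ge1$. Denote by $\mathcal M(k,d,b)$ the class of mixtures $f=\sum_{i=1}^kw_iG_i$, with $G_i=\mathcal N(\mu_i,\Sigma_i)$, such that
$$|\mu_i|\le2^b,\qquad 2^{-b}I_d\preceq\Sigma_i\preceq2^bI_d.\tag{1}$$
Every mixture with nonsingular components satisfies (1) for some $b$. We observe independent draws from an arbitrary distribution $q$. Fix $f\in\mathcal M(k,d,b)$ and put $\eta=\operatorname{TV}(q,f)$. The estimator knows neither $f$ nor $\eta$.

Measures are identified with their densities when convenient. We write $\|\sigma\|$ for the total variation norm, so $\operatorname{TV}(q,f)=\|q-f\|/2$. We write $\sigma_\pm$ for positive and negative parts and $\sigma\wedge\sigma'$ for the minimum. The deleted mass is $r=(f-q)_+$. Thus
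$$q=f-r+(q-f)_+,\qquad\|r\|=\|(q-f)_+\|=\eta.\tag{2}$$
The convolution $\sigma*\mathcal N(0,N)$ is denoted by $\sigma^N$, or by $\sigma^s$ when $N=sI_d$. The letter $C$ denotes absolute constants that may change from line to line.

For $G=\mathcal N(\mu,\Sigma)$ and $G'=\mathcal N(\mu',\Sigma')$, let $\Delta(G,G')$ be the least $\Delta\ge1$ for which
$$\Sigma'\preceq\Delta\Sigma,\qquad\|\Sigma^{-1/2}(\Sigma'-\Sigma)\Sigma^{-1/2}\|_F\le\Delta,\qquad|\Sigma^{-1/2}(\mu'-\mu)|\le\Delta,$$
and the same inequalities hold with $G,G'$ exchanged. This distance is affine invariant.

For $\gamma=\mathcal N(m,S)$, let $P^\gamma_\theta$ be the Ornstein–Uhlenbeck channel
$$x\mapsto m+(x-m)\cos\theta+Z\sin\theta,\qquad Z\sim\mathcal N(0,S).$$
It acts on densities relative to $\gamma$ by a self-adjoint operator $T_\theta$, which multiplies the Hermite part of degree $j$ by $\cos^j\theta$.

Running times count real arithmetic operations, with standard matrix computations and random variables available. Every subroutine draws fresh observations.

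**List decoding** (Ivkov and Kothari, 2022, Theorem 1.4). *Take $n=d^{\operatorname{poly}(1/\alpha)}$ independent draws from a Gaussian $G$, and replace any $(1-\alpha)n$ of them. In time $n^{\operatorname{poly}(1/\alpha)}$ one can compute $2^{\operatorname{poly}(1/\alpha)}$ Gaussians such that, with probability $0.99$, one is within distance $\operatorname{poly}(1/\alpha)$ of $G$.*

Their parameter distance is polynomially equivalent to $\Delta$. By maximal coupling, the result applies, with $\alpha/2$, to draws from any distribution $\nu$ with $\|\nu\wedge G\|\ge\alpha$. We always take $\alpha=1/(Ck^2)$ and repeat the decoder to amplify its success probability. Its cost also depends polynomially on bit lengths. This is harmless here, because we rely on it only when $G$ satisfies (1) with $O(b+\log d)$ in place of $b$.

## 3 Estimation of $f$

### 3.1 Objective Functions

We first estimate a smoothed version of a subprobability measure $\nu$ relative to a known Gaussian $\gamma$. Sampling from $\nu$ means that a draw is missing with probability $1-\|\nu\|$. Choose coordinates in which $\gamma$ is standard, and let $\mathbb B$ be a large centered ball. Over polynomials of degree at most $D$, we minimize
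$$\Phi(p)=\int_{\mathbb B}\ell(p)\,d\nu+\lambda\|p\gamma\|,\qquad\ell(y)=\int_y^\infty\min\{1,(1-z)_+\}\,dz.\tag{3}$$
An approximate minimizer $\hat p$ defines weights $u=1_{\mathbb B}\min\{1,(1-\hat p)_+\}$. With $h_{\mathbf j}$ the orthonormal Hermite polynomials, let $H$ be a sample version of
$$H_*=\sum_{|\mathbf j|\le D}(\cos\theta)^{|\mathbf j|}\Big(\int h_{\mathbf j}u\,d\nu\Big)h_{\mathbf j}.\tag{4}$$

**Proposition 3.1** *Let $\theta,\kappa,\zeta\in(0,1/2]$ and $B\ge1$. For suitable $\mathbb B,\lambda,D$, the polynomial $H$ is computed in time $d^{\operatorname{poly}(1/\theta,1/\kappa,\log(B/\zeta))}$. With probability at least $1-\zeta$, every measure $0\le g\le\nu\wedge B\gamma$ satisfies*
$$\|(H\gamma-P^\gamma_\theta g)_-\|\le\kappa\|\nu-g\|+\zeta,\qquad\|H\gamma-P^\gamma_\theta g\|\le2\|\nu-g\|+3\zeta.$$

We next combine several such estimates. Let $c$ be the absolute integer in Lemma A.3, let $\varepsilon\le1/10$, and put
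$$L_0=\lceil(2k)^{C_0k}\log(1/\varepsilon)\rceil$$
for a sufficiently large absolute constant $C_0$. A *scale* is an integer $L\ge L_0$. At scale $L$ we write $t=L^5$ and $\zeta=e^{-L}$, so that $\zeta\le\varepsilon/L^3$.

A *frame* of scale $L$ is a set $\Gamma=\{\gamma_a\}$ of at most $k$ Gaussians with pairwise distances greater than $L^{6c}$. A component $G_i$ is *covered* if it is within distance $L$ of a member of $\Gamma$. Denote by $f_0$ the sum of $w_iG_i$ over covered components, and by $W$ the total weight of the others.

Appendix B partitions $\mathbb R^d$ into cells $A_a$, one for each member of the frame. Let $H_a$ be the estimate of Proposition 3.1 for $\nu=1_{A_a}q$ and $\gamma=\gamma_a$, with $\theta=L^{-6}$, $\kappa=1/2$ and $B=e^{2L^6}$. We minimize the convex function
$$R(h)=\sum_a\big\|H_a\gamma_a-P^{\gamma_a}_\theta(1_{A_a}h)\big\|\tag{5}$$
over $h=\sum_ap_a\gamma_a$ with $\deg p_a\le t$ and $\|p_a\|_{L_2(\gamma_a)}\le3^t$. Denote by $\hat h$ a minimizer to accuracy $\zeta$. For the empty frame, $\hat h=0$.

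**Proposition 3.2** *The fit $\hat h$ is computed in time $d^{L^{O(1)}}$. With probability $1-O(k\zeta)$, there are polynomials $\pi_a$ of degree at most $t$ such that*
$$\Big\|f_0-\hat h-\sum_a\pi_a\gamma_a\Big\|\le\zeta,\qquad\sum_a\|\pi_a\gamma_a\|\le C(W+\eta+k\zeta).\tag{6}$$

### 3.2 Algorithms for Estimating $f$

By (6), it suffices to find a frame with $W<2\eta+\varepsilon$. When $W$ is larger, we search the residual $q-\hat h$ for another component. We begin with so much added noise that all components look alike, and then remove the noise in stages.

Put $L_1=L^{6c+3}$. The noise levels form a geometric grid with ratio $1+\beta$, where $\beta=(2L_1^{14}+2d+2)^{-1}$. The grid descends from $s_{\max}=d\,4^b$ to its first point $s_{\min}\le2^{-b}/d$.

A state $(s,\gamma,M)$ consists of a level, a Gaussian that guesses some $G_i^s$, and the covariance of a small additional noise. Starting from $(s_{\max},\mathcal N(0,s_{\max}I_d),s_{\max}I_d)$, we explore all branches of the following procedure to depth $k^2(L_1^{14}+1)+1$.

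**Step 1:** If $\operatorname{KL}(\gamma\|\gamma_a^s)\ge L_1^{10}$ for every $a$, let
$$E=\{y:\log(\gamma/\gamma_a^s)(y)>2L_1^6\text{ for all }a\}.$$
Keep each observation $X$ for which $X+\sqrt sZ\in E$, where $Z$ is fresh standard normal noise. List decode the kept observations, report the list, and stop this branch. Otherwise, if $s=s_{\min}$, report $\gamma$ and stop this branch.

**Step 2:** Choose $a$ with $\operatorname{KL}(\gamma\|\gamma_a^s)<L_1^{10}$, and branch over grid points $s'<s$. For $X\sim\gamma_a^{s'}$, let $\mathcal R$ be the conditional law of $X$ given $X+\sqrt{s-s'}Z$. This is a known affine Gaussian channel. Put $\gamma'=\mathcal R\gamma$, denote its covariance by $\Sigma'$, and set
$$M'=(M^{-1}+L_1^3\Sigma'^{-1})^{-1},\qquad N=s'I_d+M'.$$

**Step 3:** Estimate the positive part of $(q-\hat h)^N$ near $(\gamma')^{M'}$ and list decode it, as specified in Lemma C.2. Append the Gaussians $\gamma_{a'}^N$ for all members $\gamma_{a'}$ of the frame.

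**Step 4:** For each $\mathcal N(\mu'',\Sigma'')$ in this list, return to Step 1 with the state $(s',\mathcal N(\mu'',\Sigma''-M'),M')$.

A branch is abandoned if it produces an invalid covariance or exceeds its time bound.

**Proposition 3.3** *The search takes time $(db)^{L^{O(1)}}$. If (6) holds and $W\ge2\eta+\varepsilon$, then with probability $1-L^{O(1)}\zeta$ it reports a Gaussian within distance $L^{6c+4}$ of an uncovered component.*

The full algorithm starts from the empty frame of scale $L_0$. For each frame it records $\hat h$ and runs the search. Each reported Gaussian gives a new frame as follows. Add the Gaussian and replace $L$ by $L^{6c+4}$. Then, while two members are within distance $L^{6c}$, delete one and replace $L$ by $L^{6c+2}$. By Lemma A.1(i), these deletions keep all covered components covered. We continue to depth $k$.

## 4 Candidate Selection

Let $h_1,h_2,\ldots$ be the recorded fits. We use the minimum distance rule described by Devroye and Lugosi (2001). For every test $\psi=\operatorname{sign}(h_i-h_j)$, estimate $\int\psi\,dq$ and all $\int\psi h_l$ to accuracy $\varepsilon$. Select the fit $h$ whose largest estimated discrepancy is smallest, and return $\hat f=h_+/\int h_+$. If $h_+=0$, return a standard Gaussian. Thus $\hat f$ is described by at most $k$ Gaussians and polynomials.

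**Theorem 4.1** *There is an absolute constant $C$ with the following property. Given $k,d,b$, an accuracy $\varepsilon\le1/10$, and independent draws from any distribution $q$, one can compute $\hat f$ such that, with probability at least $0.9$,*
$$\operatorname{TV}(\hat f,q)\le C\inf_{f\in\mathcal M(k,d,b)}\operatorname{TV}(q,f)+\varepsilon.$$
*The running time and the sample size are at most $(db)^{(\log(1/\varepsilon))^{C^k}}$.*

*Proof.* Fix $f$ attaining the infimum. Along any sequence of frames there are at most $k$ additions and $k$ deletions. Hence every scale is at most $L_0^{(6c+4)^{2k}}$, and Propositions 3.2 and 3.3 give the time bound. The integrals used for selection have integrands with $L_2$ norm at most $3^t$, so simulating them fits within this bound.

As long as $W\ge2\eta+\varepsilon$, Proposition 3.3 provides a next frame that covers another component. Within $k$ steps we reach $W<2\eta+\varepsilon$. The failure probabilities along this one sequence sum to less than $0.05$ when $C_0$ is large. By (6), the corresponding fit $h_*$ satisfies $\|h_*-q\|\le C(\eta+\varepsilon)$.

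The selection estimates can all be made accurate with probability $0.95$. The test $\operatorname{sign}(h-h_*)$ then gives $\|h-h_*\|\le2\|h_*-q\|+4\varepsilon$. Taking the positive part and normalizing at most doubles the distance to $q$. Dividing $\varepsilon$ by an absolute constant completes the proof. ∎

## 5 Computational Limits

A statistical query algorithm obtains expectations under $q$ of chosen functions with values in $[-1,1]$, each up to a specified tolerance. The inverse squared tolerance plays the role of the sample size.

**Theorem 5.1** *There are absolute constants $c_0,n_0>0$ with the following property. Let $\alpha\in(0,1]$, let $n=\lfloor c_0\sqrt{\alpha k}\rfloor\ge n_0$, and let $d$ be sufficiently large in terms of $k$. Suppose a statistical query algorithm, for every $q$, returns with probability $2/3$ a distribution $\hat f$ with*
$$\operatorname{TV}(\hat f,q)\le2^n\Big\{\inf_{f\in\mathcal M(k,d,k)}\operatorname{TV}(q,f)\Big\}^\alpha+8^{-n}.$$
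*Then it makes $2^{d^{\Omega(1)}}$ queries or a query of tolerance at most $d^{-2^n/100}$.*

The proof is in Appendix D. With $\alpha=1$ and $\varepsilon=8^{-n}$, it shows that $O(\log^2(1/\varepsilon))$ components already force complexity $d^{\Omega(\varepsilon^{-1/3})}$. It also rules out error $\operatorname{poly}(k)\eta^\alpha+\varepsilon$ at complexity $d^{\operatorname{poly}(k,\log(1/\varepsilon))}$, for every fixed $\alpha>0$.

## 6 Discussion

For a fixed number of components, the optimal order of error is attainable in quasi-polynomial time. The constant in the error depends on none of $k$, $d$, the weights, or the condition numbers.

The dependence on $k$ is not fully determined. Our exponent is $(\log(1/\varepsilon))^{C^k}$, whereas the lower bound has exponent $2^{\Omega(\sqrt k)}$ and applies only to statistical query algorithms. Our estimate need not be a Gaussian mixture, singular covariances are excluded by (1), and the constant $C$ has not been optimized.

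## Appendix A: Properties of Gaussian distributions

We use three standard facts about a polynomial $p$ of degree at most $t$ under a Gaussian measure $\gamma$.

* Hypercontractivity gives $\|p\|_4\le3^{t/2}\|p\|_2$, and hence $\|p\|_2\le3^t\|p\|_1$ (O'Donnell, 2014).
* If $t=2$ and $p\ne0$, then $\gamma(|p|\le y\|p\|_2)\le C\sqrt y$ (Carbery and Wright, 2001).
* For independent standard normal $X,Z$, put $X_\omega=X\cos\omega+Z\sin\omega$. Then $p(X_\omega)$ is a trigonometric polynomial of degree at most $t$. The $L_1$ Bernstein inequality (Zygmund, 1959) and rotation invariance give
$$\mathbb E|\partial_\omega p(X_\omega)|\le t\|p\|_1.\tag{A.1}$$

Integrating (A.1) shows that
$$\|P^\gamma_\theta\sigma-\sigma\|\le t\theta\|\sigma\|\qquad\text{for }\sigma=p\gamma\text{ and for }\sigma=|p|\gamma.\tag{A.2}$$

**Lemma A.1** *Let $\Delta=\Delta(G,G')$.*

*(i) $\Delta(G,G'')\le2\Delta\cdot\Delta(G',G'')$.*

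*(ii) A common channel $x\mapsto Ax+Z$, with $A$ invertible and $Z$ Gaussian, does not increase $\Delta$. Subtracting from both covariances a common positive semidefinite matrix that is at most half of each at most doubles $\Delta$.*

*(iii) Every quadratic $Q$ satisfies $\|Q\|_{L_2(G')}\le C\Delta^2\|Q\|_{L_2(G)}$.*

*(iv) Every Gaussian $\gamma$ satisfies $\operatorname{KL}(G'\|\gamma)\le C\Delta^3\{1+\operatorname{KL}(G\|\gamma)\}$. If $\operatorname{KL}(G'\|G)\le2$, then $\Delta\le C$.*

*Proof.* Whitening by $\Sigma$ instead of $\Sigma'$ changes either norm in the definition by at most a factor $\Delta$. The triangle inequality gives (i).

For (ii), the matrix $(A\Sigma A^{\mathsf T}+\operatorname{Cov}Z)^{-1/2}A\Sigma^{1/2}$ is a contraction. The subtraction preserves differences of parameters and shrinks each covariance by at most a factor two.

Now take $G$ standard and $G'=\mathcal N(\mu,\Sigma)$. Write $Q=x^{\mathsf T}Ax-\operatorname{tr}A+v^{\mathsf T}x+v_0$ with $A$ symmetric, so that $\|Q\|^2_{L_2(G)}=2\|A\|_F^2+|v|^2+v_0^2$. Under $G'$, its mean and variance are
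$$\operatorname{tr}\{A(\Sigma-I_d)\}+\mu^{\mathsf T}A\mu+v^{\mathsf T}\mu+v_0,\qquad2\|\Sigma^{1/2}A\Sigma^{1/2}\|_F^2+|\Sigma^{1/2}(2A\mu+v)|^2.$$
This gives (iii).

With $\lambda_j$ the eigenvalues of $\Sigma$, we have $2\operatorname{KL}(G'\|G)=|\mu|^2+\sum_j(\lambda_j-1-\log\lambda_j)$. Each summand is at most $(\lambda_j-1)^2/\lambda_j$, so the divergence is at most $C\Delta^3$. If the divergence is at most 2, all $\lambda_j$ lie in a fixed compact subset of $(0,\infty)$. The summands are then comparable to $(\lambda_j-1)^2$, and $\Delta\le C$.

Finally, $Q=\log(G/\gamma)$ satisfies $\mathbb E_GQ_-\le1$, so $\|Q\|_{L_2(G)}\le9\{\operatorname{KL}(G\|\gamma)+2\}$. Apply (iii) in $\operatorname{KL}(G'\|\gamma)=\operatorname{KL}(G'\|G)+\mathbb E_{G'}Q$. ∎

**Lemma A.2** *If $\Delta(G,\gamma)\le L$ and $L$ exceeds an absolute constant, there is a polynomial $p$ of degree at most $L^5$ with $\|p\gamma\|\le1$ and $\|G-p\gamma\|\le e^{-L}/2$. Moreover,*
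$$\|(G-e^{L^6}\gamma)_+\|\le e^{-L}.$$

*Proof.* Take $\gamma$ standard and $G=\mathcal N(\mu,\operatorname{diag}\lambda_j)$. Then $\sqrt{G\gamma}=z\tilde G$ with $z\le1$. The Gaussian $\tilde G$ has means $\mu_j/(1+\lambda_j)$ and variances $1+e_j$, where $e_j=(\lambda_j-1)/(\lambda_j+1)$ and $|e_j|\le1-1/L$.

Set $\cos^2\theta=1-1/(2L)$. Then $\tilde G=P^\gamma_\theta G^\sharp$ for a Gaussian $G^\sharp$ with means $m_j$ and variances $1+e'_j$, where
$$|e_j'|\le1-\frac1{2L},\qquad\sum_je_j'^2\le4L^2,\qquad\sum_jm_j^2\le2L^2.$$
Direct integration gives
$$\|G^\sharp/\gamma\|_{L_2(\gamma)}^2=\prod_j(1-e_j'^2)^{-1/2}\exp\{m_j^2/(1-e_j')\}\le e^{CL^3}.$$
Hence the Hermite tail of $\psi=\sqrt{G/\gamma}=z\tilde G/\gamma$ beyond degree $J$ has norm at most $\exp\{CL^3-J/(4L)\}$. Take $J=\lfloor L^5/2\rfloor$ and $p=(\psi^{\le J})^2$. Since $\|\psi\|_2=1$, we have $\|\psi^2-p\|_1\le2\|\psi^{>J}\|_2$. The last claim follows from $\int(p-B)_+\gamma\le\|p\|_2^2/B\le9^{L^5}/B$. ∎

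Call $\rho$ a *$t$-tilt* of $\gamma$ if $\rho=(|p|\gamma_0)^N$, where $\deg p\le t$, $N\succeq0$, and $\gamma_0$ is a Gaussian with $\gamma_0^N=\gamma$.

**Lemma A.3** *There is an absolute integer $c$ with the following property. If $t\ge1$, $0<\delta\le1/2$ and $\Delta(\gamma,\gamma')>(t/\delta)^c$, one can compute a set $E$ such that*
$$\rho(E^c)\le\delta\|\rho\|,\qquad\rho'(E)\le\delta\|\rho'\|$$
*for all $t$-tilts $\rho$ of $\gamma$ and $\rho'$ of $\gamma'$. In particular, $\|\rho\wedge\rho'\|\le\delta(\|\rho\|+\|\rho'\|)$.*

*Proof.* Cauchy–Schwarz and hypercontractivity give, for every set $A$,
$$\rho(A)\le3^t\gamma(A)^{1/2}\|\rho\|.\tag{A.3}$$
If $A$ is a slab whose half-width is $x$ standard deviations of $\gamma$, then also
$$\rho(A)\le4\sqrt{tx}\,\|\rho\|.\tag{A.4}$$

To prove (A.4), assume $x\le1$. For $N=0$, (A.2) gives $\rho(A)\le(t\theta+x/\sin\theta)\|\rho\|$. At $\theta=\sqrt{x/t}$ this is at most $3\sqrt{tx}\|\rho\|$. For general $N$, either $\gamma_0$ or the noise supplies at least half of the variance across the slab. Condition on the noise in the first case and on the other summand in the second.

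Let $y=4t/\delta$, and let $K$ be a sufficiently large absolute power of $t/\delta$. Suppose that in some direction the variance of $\gamma'$ is at most $1/K$ times that of $\gamma$. Let $E^c$ be the slab in that direction within $y$ standard deviations of the mean of $\gamma'$. Then (A.3) gives $\rho'(E)\le\delta\|\rho'\|$, and (A.4) with $x=y/\sqrt K$ gives $\rho(E^c)\le\delta\|\rho\|$. The opposite case is symmetric.

Otherwise take $\gamma$ standard and $\gamma'=\mathcal N(\mu,\Sigma)$, with eigenvalues in $[1/K,K]$. Define $e_j$ as in Lemma A.2. Then
$$\int\sqrt{\gamma\gamma'}=\prod_j(1-e_j^2)^{1/4}e^{-\mu_j^2/(4+4\lambda_j)}\le\exp\Big\{-\frac{\|\Sigma-I_d\|_F^2+|\mu|^2}{16K^2}\Big\}.$$
Here $\Delta(\gamma,\gamma')\le K\max(1,\|\Sigma-I_d\|_F,|\mu|)$. So if $\Delta(\gamma,\gamma')>K^3$, the integral is at most $e^{-K^2/16}$. It bounds both $\gamma(E^c)$ and $\gamma'(E)$ for $E=\{\gamma\ge\gamma'\}$, and (A.3) completes the proof. ∎

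## Appendix B: Proofs of Propositions 3.1 and 3.2

The next lemma ensures that outliers cannot make a substantial negative contribution to (4).

**Lemma B.1** *For $\theta,\kappa,\xi\in(0,1/2]$ there is $D=\operatorname{poly}(1/\theta,1/\kappa,\log(1/\xi))$ with the following property. For every measurable set $A$, the function $\varphi=T_\theta1_A$ and its truncation $p=\varphi^{\le D}$ satisfy*
$$\|p-\varphi\|_1\le\xi,\qquad\|p+\kappa-U^2\|_1\le\xi$$
*for some polynomial $U$ of degree at most $D/2$.*

*Proof.* For $g\in L_2(\gamma)$, consider $g(X_\omega)$ with $\omega$ uniform on the circle. Let $e_m(g)$ be its $L_2$ distance, jointly in $(X,Z,\omega)$, from the trigonometric polynomials of degree $m$ in $\omega$ with coefficients depending on $(X,Z)$. Let $g_j$ be the Hermite parts of $g$. Since $\mathbb E\,g(X_0)g(X_\omega)=\sum_j\|g_j\|_2^2\cos^j\omega$, we have
$$e_m(g)^2=\sum_j\|g_j\|_2^2\Pr(|S_j|>m),$$
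where $S_j$ is a simple random walk. The bound $\Pr(|S_j|\le m)\le3m/\sqrt j$ therefore gives
$$e_m(g)\le\|g^{>m}\|_2,\qquad\|g^{>16m^2}\|_2\le2e_m(g).\tag{B.1}$$

In particular $e_m(\varphi)\le\cos^m\theta$. The de la Vallée Poussin mean of $\varphi(X_\omega)$ has degree at most $2m$, takes values in $[-3,3]$, and is within $e_m(\varphi)$ of $\varphi(X_\omega)$ in $L_2$.

The Taylor polynomial of degree $J$ of $\sqrt{\kappa+y}$ at $y=1$ has error at most $2(1+\kappa)^{-J}$ on $[0,1]$. Its Lipschitz constant on $[-3,3]$ is at most $8^J$. Composing the two approximations gives
$$e_{2mJ}(\sqrt{\kappa+\varphi})\le2(1+\kappa)^{-J}+8^J\cos^m\theta.$$
Choose $J=O(\kappa^{-1}\log(1/\xi))$ and then $m=O(J/\theta^2)$ to make this at most $\xi/12$. Let $D=128m^2J^2$ and $U=(\sqrt{\kappa+\varphi})^{\le D/2}$. By (B.1), $\|\sqrt{\kappa+\varphi}-U\|_2\le\xi/6$, so $\|\kappa+\varphi-U^2\|_1\le\xi/2$. Finally, $\|p-\varphi\|_1\le\cos^D\theta\le\xi/2$. ∎

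**Proof of Proposition 3.1.** Take $\lambda=8B/\zeta$, $\xi=\zeta/(8\lambda)$, and $D$ from Lemma B.1. Let $\mathbb B$ have radius $\sqrt d+\sqrt{2\log\lambda}$, so that $\gamma(\mathbb B^c)\le1/\lambda$. There is $K=(d+D+\log\lambda)^{O(D)}$, with $K\ge2$, such that $\sup_{\mathbb B}|p|\le K\|p\|_1$ whenever $\deg p\le D$.

Since $\Phi(0)\le1/2$, a minimizer of (3) has $L_2$ norm at most $3^D$. On this finite-dimensional ball, sample averages approximate $\Phi$ uniformly. The subgradient method therefore finds $\hat p$ with $\Phi(\hat p)\le\min\Phi+K^{-2}$ within the stated time. Sample means likewise give $\|H-H_*\|_2\le\zeta/4$.

We have $\lambda\|\hat p\|_1\le1$, and $1-u\le|\hat p|$ on $\mathbb B$. Hence
$$\int(1-u)\,d\gamma\le2/\lambda=\zeta/(4B).\tag{B.2}$$
The derivative $\ell'$ is 1-Lipschitz. For $\deg p\le D$, $\|p\|_1=1$ and $x=K^{-2}$,
$$-K^{-2}\le\Phi(\hat p+xp)-\Phi(\hat p)\le-x\int pu\,d\nu+x^2K^2/2+x\lambda.$$
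Thus $|\int pu\,d\nu|\le(\lambda+2)\|p\|_1$. Since $g\le B\gamma$, the nonnegative measure $o=u(\nu-g)$ satisfies
$$\Big|\int p\,do\Big|\le2\lambda\|p\|_1\qquad(\deg p\le D).\tag{B.3}$$

Fix a set $A$, and take $\varphi,p,U$ from Lemma B.1. By (4),
$$\int_AH_*\gamma=\int pu\,dg+\int p\,do.$$
By (B.2), the first term is at least $(P^\gamma_\theta g)(A)-B\xi-\zeta/4$. Applying (B.3) to $p+\kappa-U^2$ shows that the second is at least $-\kappa\|\nu-g\|-\zeta/4$. Since $A$ is arbitrary, the first inequality of the proposition follows. The second follows from $\int H\gamma\le\|\nu\|+\zeta$ and $\|\sigma\|=\int\sigma+2\|\sigma_-\|$. ∎

We also need to smooth known functions. Suppose that $\mathcal K$ is a Gaussian channel or the identity, and that $\mathcal K\gamma_a\le B\gamma$ on $A$. By conditional Jensen's inequality,
$$\|1_A\mathcal K(p\gamma_a)/\gamma\|_{L_2(\gamma)}\le\sqrt B\,\|p\|_{L_2(\gamma_a)}.\tag{B.4}$$
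For $\deg p\le t$ and $\|p\|_2\le3^t$, the measure $P^\gamma_\theta\{1_A\mathcal K(p\gamma_a)\}$ is therefore within $\zeta$ of its Hermite truncation at degree $O(\theta^{-2}\{t+\log(B/\zeta)\})$. The coefficients are linear in $p$. They can be computed by simulation, with variances bounded by hypercontractivity.

**Proof of Proposition 3.2.** Apply Lemma A.3 with $\delta=1/L$ to each pair in the frame. This gives sets $E_{aa'}=E_{a'a}^c$, with $E_{aa'}$ carrying the tilts of $\gamma_a$. The sets
$$\bigcap_{a'\ne a}\big(E_{aa'}\cap\{\gamma_{a'}\le e^{L^6}\gamma_a\}\big)$$
are disjoint. Extend them to a partition $(A_a)$ by assigning each remaining point to a member with the largest density there. Then
$$\gamma_{a'}\le e^{L^6}\gamma_a\ \text{ on }A_a,\qquad\|1_{A_a^c}\,p\gamma_a\|\le(2k/L)\|p\gamma_a\|\quad(\deg p\le t).\tag{B.5}$$
The second bound uses (A.3) and $\gamma_a(\gamma_{a'}>e^{L^6}\gamma_a)\le e^{-L^6}$. By (B.4) and (B.5), the convex problem (5) can be evaluated and solved to the required accuracy in time $d^{L^{O(1)}}$.

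For $h=\sum_ap_a\gamma_a$, (A.2) and (B.5) give
$$\sum_a\|P^{\gamma_a}_\theta(1_{A_a}h)-p_a\gamma_a\|\le\Big(\frac{4k}L+t\theta\Big)\sum_a\|p_a\gamma_a\|.$$
The factor is at most $1/2$, so
$$\sum_a\|p_a\gamma_a\|\le2\sum_a\|P^{\gamma_a}_\theta(1_{A_a}h)\|.\tag{B.6}$$

Lemma A.2 provides a feasible $h^*$ with $\|h^*-f_0\|\le\zeta$. Put $g_a=1_{A_a}(f_0\wedge q\wedge e^{2L^6}\gamma_a)$. By (2), Lemma A.2 and (B.5),
$$\sum_a\|1_{A_a}f_0-g_a\|\le\eta+\zeta,\qquad\sum_a\|1_{A_a}q-g_a\|\le W+\eta+\zeta.$$
Proposition 3.1 now gives $R(h^*)\le C(W+\eta+k\zeta)$. Write $h^*-\hat h=\sum_a\pi_a\gamma_a$. By (B.6), $\sum_a\|\pi_a\gamma_a\|\le2\{R(h^*)+R(\hat h)\}$, which proves (6). ∎

## Appendix C: Proof of Proposition 3.3

Assume (6) and $W\ge2\eta+\varepsilon$. Then $\zeta\le W/L^3$, and
$$\sum_a\|\pi_a\gamma_a\|\le CW,\qquad\|q-\hat h\|\le CW.\tag{C.1}$$

The deleted mass $r$ may hide any particular uncovered component, so we follow a set of them. For a nonempty set $I$ of uncovered indices, put $f_I=\sum_{i\in I}w_iG_i$. Call $I$ *visible at $N$* if
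$$\big\|\{(f_I-r)^N\}_+\big\|\ge\frac{|I|^2W}{2k^2}.\tag{C.2}$$
The set of all uncovered indices is visible at every $N$, because $W-\eta\ge W/2$. Convolution cannot increase the mass of a positive part. Hence a set visible at $N$ is visible at every $N'$ with $0\preceq N'\preceq N$.

The positive part in (C.2) is at most $f_I^N$. Every visible set therefore contains an index $i$ such that
$$v=\{(f_I-r)^N\}_+\wedge w_iG_i^N\quad\text{has mass at least }W/(2k^2).\tag{C.3}$$

**Lemma C.1** *If $I$ is minimal under inclusion among the sets visible at $N$, then $\Delta(G_i^N,G_j^N)\le L$ for all $i,j\in I$.*

*Proof.* Partition $I$ into nonempty sets $I_1,I_2$. For nonnegative numbers,
$$(x+y-z)_+\le(x-z)_++(y-z)_++x\wedge y.$$
Minimality and (C.2) give $\|f_{I_1}^N\wedge f_{I_2}^N\|\ge|I_1||I_2|W/k^2$. The left side is at most $W\sum_{i\in I_1,j\in I_2}\|G_i^N\wedge G_j^N\|$. So some pair across the partition has overlap at least $k^{-2}$, and by Lemma A.3 its distance is at most $(3k^2)^c$.

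Such pairs thus form a connected graph on $I$. By Lemma A.1(i), all distances are at most $\{2(3k^2)^c\}^k\le L$. ∎

**Lemma C.2** *Put $\theta=L_1^{-12}$. Let $I$ be visible at $N$. Suppose we are given $\gamma^\circ=\mathcal N(m,S)$ with $S\sin^2\theta\preceq N$ and $\Delta(\gamma^\circ,G_i^N)\le L_1^2$ for all $i\in I$. Without knowing $I$, we can compute in time $(db)^{L^{O(1)}}$ a list that, with probability $1-O(\zeta)$, contains a Gaussian within distance $L^{6c}$ of $G_i^N$ for some $i\in I$.*

*Proof.* The list includes every $\gamma_a^N$. We may therefore assume that $\Delta(G_i^N,\gamma_a^N)>L^{6c}$ for all $i\in I$ and all $a$. Lemma A.3 and (C.1) then give
$$\sum_a\big\|w_iG_i^N\wedge(|\pi_a|\gamma_a)^N\big\|\le CkW/L\qquad(i\in I).\tag{C.4}$$

*Construction.* Write $P=P_\theta^{\gamma^\circ}$, and let $\mathcal K$ be the channel
$$x\mapsto m+(x-m+Z)/\cos\theta,\qquad Z\sim\mathcal N(0,N-S\sin^2\theta).$$
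Then $P\mathcal K\sigma=\sigma^N$ for every $\sigma$. By affine invariance and Lemma A.1(ii), $\Delta(\mathcal KG_i,\gamma^\circ)\le2L_1^2$ for $i\in I$. Set
$$B_0=e^{(2L_1^2)^6},\qquad B_1=kB_0/\zeta,\qquad B=e^{L^6}B_1,\qquad A=\{\mathcal K\gamma_a\le B_1\gamma^\circ\text{ for all }a\}.$$
Apply Proposition 3.1 to $\nu=1_A\mathcal Kq$ and $\gamma^\circ$, with $\kappa=1/L$, to obtain $H$. Using (B.4), compute a polynomial $\hat H$ with $\|\hat H\gamma^\circ-P(1_A\mathcal K\hat h)\|\le\zeta$. Put $Y=(H-\hat H)\gamma^\circ$. We list decode the distribution proportional to $Y_+\wedge B_0\gamma^\circ$, which we sample by rejection from $\gamma^\circ$.

*Analysis.* Markov's inequality gives $\gamma^\circ(A^c)\le k/B_1$. By Lemma A.2, $(\mathcal KG_i)(A^c)\le2\zeta$ for $i\in I$. The same lemma shows that $1_A\mathcal K(f_0+f_I)$ exceeds $B\gamma^\circ$ by a measure of mass at most $\zeta$.

Let $\sigma=1_A\mathcal K(f_0+f_I-r)$ and $g=\sigma_+\wedge B\gamma^\circ$. By (2), $\sigma\le\nu$ and $\|\nu-\sigma\|\le W+\eta$. Consequently,
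$$g\le\nu,\qquad\|(\sigma-g)_+\|\le\zeta,\qquad\|\nu-g\|\le2W.$$
The second inequality of Proposition 3.1 and (C.1) give $\|Y\|\le CW$. The first inequality and (6) give
$$Y\ge(f_I-r)^N-\sum_a(|\pi_a|\gamma_a)^N-e,\qquad e\ge0,\quad\|e\|\le CW/L.$$

Take $i$ and $v$ from (C.3). Pointwise,
$$Y_+\wedge w_iG_i^N\ge v-\sum_a\big\{v\wedge(|\pi_a|\gamma_a)^N\big\}-e.$$
By (C.4), the right side has integral at least $W/(3k^2)$. By Lemma A.2, truncation at $B_0\gamma^\circ$ reduces this overlap by at most $\zeta$.

Since $\|Y\|\le CW$ and $w_i\le W$, the decoded distribution has overlap at least $1/(Ck^2)$ with $G_i^N$. The rejection sampler accepts with probability at least $\varepsilon/(4k^2B_0)$. List decoding therefore returns a Gaussian within distance $\operatorname{poly}(k)\le L$ of $G_i^N$ in the stated time. ∎

**A successful branch.** We construct a branch of the search together with shrinking sets $I$. Its state $(s,\gamma,M)$ at depth $n$ will satisfy:

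* (I1) $I$ is visible at $sI_d+M$.
* (I2) $\Delta(\gamma,G_i^s)\le L_1$ for all $i\in I$.
* (I3) $M^{-1}\preceq(n+1)L_1^5(\Sigma_i+sI_d)^{-1}$ for all $i\in I$.

By (1), these hold initially with $I$ the set of all uncovered indices.

Suppose they hold and Step 1 does not stop. Let $a$ be the index chosen in Step 2, and write $K_{ia}(s)=\operatorname{KL}(G_i^s\|\gamma_a^s)$. By Lemma A.1(iv), $K_{ia}(s)\le L_1^{14}$ for all $i\in I$. By data processing, each $K_{ia}$ can only increase as $s$ decreases.

These divergences change slowly along the grid. Let $T$ be the sum of the trace term and the mean term in the Gaussian formula for $2K_{ia}(s)$. Since $\log x\le x/2$, we have $T\le4K_{ia}(s)+2d$. Dividing $s$ by $1+\beta$ multiplies $T$ by at most $1+\beta$ and raises the log determinant term by at most $d\beta$. So one grid step raises $K_{ia}$ by at most 1 whenever $K_{ia}\le L_1^{14}+1$.

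Let $s'$ be the largest grid point below $s$ at which $K_{ia}(s')\ge K_{ia}(s)+1$ for some $i\in I$. If there is none, let $s'=s_{\min}$. In either case,
$$K_{ia}(s')-K_{ia}(s)\le2\qquad\text{for all }i\in I.$$
Each move that does not end at $s_{\min}$ raises one of at most $k^2$ nonnegative monotone quantities by at least 1, from a value at most $L_1^{14}$. The branch therefore stays within the prescribed depth.

The chain rule for the pair of observations at levels $s'$ and $s$ gives
$$\operatorname{KL}(G_i^{s'}\|\mathcal RG_i^s)\le K_{ia}(s')-K_{ia}(s)\le2.$$
Lemma A.1 and (I2) then yield $\Delta(\gamma',G_i^{s'})\le CL_1\le L_1^2$ for all $i\in I$. From the definition of $M'$,
$$M'\preceq M,\qquad M'\preceq L_1^{-1}(\Sigma_i+s'I_d),\qquad M'^{-1}\preceq(n+2)L_1^5(\Sigma_i+s'I_d)^{-1}.\tag{C.5}$$

By the first inequality, $I$ is visible at $N=s'I_d+M'$. Replace $I$ by a minimal visible subset. Then (I1) and (I3) hold at the next depth.

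The Gaussian $\gamma^\circ=(\gamma')^{M'}$ is within distance $L_1^2$ of every $G_i^N$ with $i\in I$. Its covariance $S$ satisfies
$$S\preceq2\Sigma'\preceq2(n+2)L_1^7M'\preceq L_1^{22}N.$$
So Lemma C.2 applies. Together with Lemma C.1, it provides a listed Gaussian within distance $2L^{6c+1}\le L_1/2$ of every $G_i^N$ with $i\in I$. By (C.5), $M'$ is at most half of the covariance of either Gaussian. Subtracting $M'$ and using Lemma A.1(ii) restores (I2).

**The end of the branch.** If the branch reports $\gamma$ at $s_{\min}$, then $\Delta(G_i^{s_{\min}},G_i)\le2$ gives $\Delta(\gamma,G_i)\le4L_1\le L^{6c+4}$ for $i\in I$.

Otherwise every quadratic $Q_a=\log(\gamma/\gamma_a^s)$ has $\|Q_a\|_{L_2(\gamma)}\ge L_1^{10}$. For $i\in I$, Lemma A.1(iii) gives $\|Q_a\|_{L_2(G_i^s)}\ge L_1^8/C$. By the Carbery–Wright inequality,
$$G_i^s(|Q_a|\le2L_1^6)\le C/L_1\le1/L.$$
Markov's inequality bounds both $\gamma(Q_a<-2L_1^6)$ and $\gamma_a^s(Q_a>2L_1^6)$ by $e^{-2L_1^6}$. Lemma A.2 now shows that
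$$G_i^s(E^c)\le2k/L\quad(i\in I),\qquad f_0^s(E)\le2\zeta.$$

An observation is thus kept with probability at most $W+\eta+2\zeta\le2W$. Apply (C.3) with $N=0$. The resulting $v$ is dominated by both $q$ and $w_iG_i$, and its kept part has mass at least
$$W/(2k^2)-2kW/L\ge W/(3k^2).$$
The law of a kept observation therefore has overlap at least $1/(6k^2)$ with $G_i$. List decoding reports a Gaussian within distance $\operatorname{poly}(k)\le L$ of $G_i$.

The grid has $\operatorname{poly}(d,b,L)$ points, each state has $(db)^{L^{O(1)}}$ successors, and the depth is $L^{O(1)}$. This gives the running time. Only the $L^{O(1)}$ subroutine calls on the successful branch need to succeed, which gives the probability bound. ∎

## Appendix D: Proof of Theorem 5.1

For a univariate law $A$ and a unit vector $v$, let $q_v$ have law $A$ along $v$ and be independently standard normal on $v^\perp$. We use the following case of Diakonikolas, Kane, Ren and Sun (2023, Theorem 1.5).

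*Suppose $A$ matches the first $t$ moments of $\mathcal N(0,1)$, where $t\le\sqrt d/\log d$ is even and $d$ is sufficiently large. Distinguishing $\mathcal N(0,I_d)$ from $q_v$, for uniform $v$, with probability $2/3$ requires $2^{d^{\Omega(1)}}$ statistical queries or a query of tolerance $O_t(d^{-t/16})$.*

Let $\phi_\sigma$ be the density of $\mathcal N(0,\sigma^2)$, and let $\phi=\phi_1$. Set
$$\sigma=2^{-n},\qquad w=4^{-n},\qquad t=2^{n-2},\qquad J=\lceil4n/\alpha\rceil.$$
We remove the narrow piece $w\phi_\sigma$ from $\phi$ using few components, and insert a piece with the same low moments. A correction far smaller than $w$ then matches exponentially many moments.

*Removing the narrow piece.* The function $u=\phi_{\sqrt{15}/4}-\frac14\phi_{\sqrt3/4}$ is nonnegative, because $\sqrt5<4$. It satisfies $u*\phi_{1/4}=\phi-\frac14\phi_{1/2}$. As in Moitra and Valiant (2010), we replace the convolution by a lattice sum, here with spacing $h=1/(2\sqrt J)$.

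For $a\in\{\sqrt{15}/4,\sqrt3/4\}$, completing the square gives
$$\phi_a(y)\phi_{1/4}(x-y)=(\phi_a*\phi_{1/4})(x)\,\phi_\tau(y-z),$$
where $z$ depends on $x$ and $\tau^{-2}=a^{-2}+16\le22$. Poisson summation gives $\sum_jh\phi_\tau(jh-z)=1+O(e^{-J})$ uniformly in $z$. Dropping the terms with $|j|>4J$ costs another $O(e^{-J})$ in norm. Hence
$$\Big\|\phi-\tfrac14\phi_{1/2}-\sum_{|j|\le4J}h\,u(jh)\,\phi_{1/4}(\cdot-jh)\Big\|\le Ce^{-J}.$$
Apply rescalings of this bound to the telescoping sum
$$\phi-w\phi_\sigma=\sum_{l=0}^{n-1}4^{-l}\big(\phi_{2^{-l}}-\tfrac14\phi_{2^{-l-1}}\big).$$
It follows that $\phi-w\phi_\sigma$ is within $Ce^{-J}$ of a nonnegative combination of at most $9nJ$ Gaussians.

*Inserting a new piece.* Following Diakonikolas, Kane and Stewart (2017), let $Q$ be the $J$-point Gaussian quadrature rule for $\mathcal N(0,1-\tau_0^2)$, convolved with $\mathcal N(0,\tau_0^2)$, where $\tau_0=1/(100J)$. It is symmetric and matches the first $2J-1$ moments of $\phi$. Its even moments are at most those of $\phi$, by the sign of the quadrature remainder.

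The intervals of radius $3\tau_0$ about the nodes have $Q$-mass at least $0.99$ and $\phi$-mass at most $0.03$. Thus $\operatorname{TV}(Q,\phi)\ge0.9$. Denote by $Q_\sigma$ the law $Q$ scaled by $\sigma$.

*Matching $t$ moments.* Let $\deg p\le t$, with norms taken under $\phi$. By (A.1), $\|p'\|_1\le2t\|p\|_1$. Also
$$|p(0)|\le\int_0^1(|p|+|p'|)\,dx\le15t\|p\|_1.$$
Hence $|p^{(j)}(0)|\le15t(2t)^j\|p\|_1$. Since $2t\sigma=1/2$, Taylor expansion gives, for $n\ge3$,
$$w\Big|\int p\,(Q_\sigma-\phi_\sigma)\Big|\le15wt\sum_{j\ge2J}2^{-j}\|p\|_1\le4^{-J}\|p\|_1.$$
By the Hahn–Banach theorem there is a function $\chi$ with $|\chi|\le4^{-J}$ such that
$$A=(1+\chi)\phi+w(Q_\sigma-\phi_\sigma)$$
has the same moments as $\phi$ in degrees $0,\ldots,t$. Because $w\phi_\sigma\le\sigma\phi$, it is a probability density. Moreover,
$$\operatorname{TV}(A,\phi)\ge0.9w-4^{-J}\ge w/2.$$

*Conclusion.* After normalizing the weights, $A$ is within $Ce^{-J}$ of a mixture of at most $10nJ$ Gaussians. For small $c_0$ this number is at most $k$. For large $n_0$ the means, which are $O(\sqrt J)$, and the variances, which lie in $[\sigma^2\tau_0^2,1]$, satisfy (1) with $b=k$. Every $q_v$ is therefore within distance $\eta\le Ce^{-J}$ of $\mathcal M(k,d,k)$, and $\eta^\alpha\le16^{-n}$.

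On input $\mathcal N(0,I_d)$, the assumed algorithm returns a distribution within $8^{-n}$ of $\mathcal N(0,I_d)$. On input $q_v$, it returns one within $2\cdot8^{-n}$ of $q_v$. That output is at distance at least $4^{-n}/2-2\cdot8^{-n}>8^{-n}$ from $\mathcal N(0,I_d)$. Comparing the output with $\mathcal N(0,I_d)$ thus solves the testing problem without further queries. For large $d$ we have $O_t(d^{-t/16})\le d^{-2^n/100}$, which proves the theorem. ∎
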